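\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}
\title{Almost no $6$-manifold is K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among the simply connected closed $6$-manifolds with torsion free cohomology and given Betti numbers, those homeomorphic to a K\"ahler manifold have density zero. This confirms an expectation of Schreieder and Tasin, without their spin assumption. The main ingredients are an asymptotic restriction on the second Chern class of Calabi--Yau threefolds and a boundedness theorem for minimal elliptic threefolds.
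\end{abstract}
\maketitle

\section{Introduction}

Simply connected $6$-manifolds are classified by a few algebraic invariants, so the K\"ahler manifolds among them determine a subset of a lattice. Schreieder and Tasin \cite{ST} proved that only finitely many spin $6$-manifolds with given Betti numbers underlie a variety of general type. They also found infinitely many non-K\"ahler manifolds in the homotopy type of each simply connected spin K\"ahler threefold with $H^3(X,\Z)=0$. From this they predicted that most spin $6$-manifolds admit no K\"ahler structure of any Kodaira dimension. We prove this for spin and non-spin manifolds alike.

\subsection{K\"ahler manifolds have density zero}
Let $\Lambda_r$ be the lattice of pairs $(F,p)$, where $F$ is an integral symmetric trilinear form and $p$ an integral linear form on $\Z^r$. It has rank $N=\binom{r+2}{3}+r$. A subset has \emph{density zero} if it has $o(T^N)$ elements with all coefficients in $[-T,T]$, as $T\to\infty$. A closed oriented $6$-manifold $M$ with a basis of $H^2(M,\Z)/\mathrm{torsion}$ defines a point $(F_M,p_1(M))\in\Lambda_{b_2(M)}$, where $F_M$ is the cup product.

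\begin{theorem}\label{thm:main}
Fix $r\geq1$ and $b\geq0$. The pairs $(F_X,p_1(X))$ of compact K\"ahler threefolds $X$ with $b_2(X)=r$ and $b_3(X)\leq b$, taken with respect to all bases, have density zero in $\Lambda_r$.
\end{theorem}

No assumption on $\pi_1(X)$ is made here. Now fix $b_2=r$, an even number $b_3$ and $w_2\in(\Z/2)^r$. By Wall and Jupp, the simply connected $6$-manifolds with torsion free cohomology, these invariants and a basis of $H^2$ are classified by the pairs $(F,p)$ such that $F(W,W,W)\equiv p(W) \bmod 48$ for all integral lifts $W$ of $w_2$, see \cite[Section 1]{OV}. These pairs form a sublattice of finite index in $\Lambda_r$. Since rational Pontryagin classes are homeomorphism invariants, we obtain the following.

\begin{corollary}\label{cor:main}
Among the simply connected $6$-manifolds with torsion free cohomology and given $b_2\geq1$, $b_3$ and $w_2$, those homeomorphic to a K\"ahler manifold have density zero.
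\end{corollary}

\subsection{Calabi--Yau threefolds are rare}
The case $c_1=0$ is the main obstacle to Theorem \ref{thm:main}. It is not known whether Calabi--Yau threefolds with given Betti numbers have finitely many topological types, and the Hodge--Riemann relations and Miyaoka's inequality leave a region of positive density in $\Lambda_r$.

\begin{theorem}\label{thm:CY}
The pairs $(F_X,p_1(X))$ of compact K\"ahler threefolds with $b_2(X)=r$ and vanishing real first Chern class have density zero in $\Lambda_r$.
\end{theorem}

Wilson \cite{Wi} and Li \cite{Li} study the complementary problem of bounding the Calabi--Yau threefolds with one fixed pair $(F,p)$. We use Wilson's results on flops and exceptional divisors. Limits of ample classes of norm one, second order estimates for the volume and the resulting tangency to the cubic appear, for a fixed cubic form, in \cite[Section 3]{Li}. Our invariants tend to infinity, and we control the limit by a bounded negativity inequality (Lemma \ref{lem:negativity}) and an upper bound for $c_2$ (Proposition \ref{prop:c2}). The latter uses that a curve of small Seshadri ratio makes leading terms of sections unstable, an idea which also occurs in the work of Xu \cite[Section 12]{Xu}.

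\subsection{Minimal threefolds with nonsingular cubic form}
We call $F$ \emph{nonsingular} if $F(x,x,\cdot)\neq0$ for all nonzero $x\in\C^r$. This condition was used by Cascini and Tasin \cite{CT} in their study of Chern numbers.

\begin{theorem}\label{thm:bounded}
The smooth projective threefolds $X$ with bounded Betti numbers such that $K_X$ is nef, $F_X$ is nonsingular and $\chi(\OO_X)\neq0$ form a bounded family.
\end{theorem}

For varieties of general type this is contained in \cite{ST,MST}. In Kodaira dimension two, Filipazzi, Hacon and Svaldi \cite{FHS} proved boundedness when the Iitaka volume and the degree of a multisection are fixed. We show that the Betti numbers leave finitely many choices for both. The bound on the multisection is a topological counterpart of Gross's use of Tate--Shafarevich groups \cite{Gr}.

\begin{corollary}\label{cor:homotopy}
Let $r\geq4$. The forms $F_X$ of compact K\"ahler threefolds with $b_2=r$, $b_3\leq b$ and nontrivial canonical bundle have density zero. For $r\geq5$ they are not Zariski dense.
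\end{corollary}

So if $b_2\geq4$ and $w_2\neq0$, one may replace ``homeomorphic'' by ``homotopy equivalent'' in Corollary \ref{cor:main}. We do not prove this for spin manifolds.

\subsection{Conventions}
Manifolds are smooth, closed and connected, and varieties are complex. We write $F(x)=F(x,x,x)$ and $F_x=F(x,\cdot,\cdot)$. The \emph{rank} of $x$ is the rank of the bilinear form $F_x$. A \emph{Calabi--Yau threefold} is a smooth projective threefold with trivial canonical bundle and finite fundamental group.

\section{Preliminaries}

\subsection{Cubic forms and thin sets}
A subset of $\Q^n$ is \emph{thin} if it lies in $\phi(Z(\Q))$ for a morphism $\phi:Z\to\mathbb A^n$ over $\Q$ without rational sections, where $Z$ is a possibly reducible variety of dimension at most $n$. Subsets which are not Zariski dense are thin. The integral points of a thin set have density zero \cite[Chapter 3]{Se}.

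For $x\neq0$, the map $F\mapsto F_x$ is onto the space of symmetric bilinear forms. In that space, the forms of corank at least $s$ are an irreducible subvariety of codimension $\binom{s+1}2$. All our dimension counts rest on these two facts.

\begin{lemma}\label{lem:rank}
\begin{enumerate}
\item The forms $F$ with a nonzero rational vector of rank at most $2$ form a thin set if $r=4$, and are not Zariski dense if $r\geq5$.
\item If $r=3$, the forms with a nonzero vector of rank at most $1$ are not Zariski dense.
\item If $r\geq2$, the pairs $(F,p)$ with a vector $x\neq0$ of rank at most $2$ such that $F(x)=p(x)=0$ are not Zariski dense.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $[x]$ has $r-1$ parameters. It imposes $\binom{r-1}2$, $3$ and $\binom{r-1}2+2$ conditions, respectively. This leaves only $r=4$ in (1). There the variety of pairs $(F,[x])$ is irreducible, and its general fibre consists of the ten vertices of Sylvester's pentahedron. So it has no rational section.
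\end{proof}

\begin{lemma}\label{lem:nonsing}
Let $X$ be a compact K\"ahler threefold with $F_X$ nonsingular.
\begin{enumerate}
\item We have $h^{1,0}=h^{2,0}=0$. So $X$ is projective and $H^2(X,\Z)$ consists of divisor classes.
\item $X$ maps neither onto a curve nor onto a normal projective surface of Picard number at least two.
\item If $K_X\equiv0$, then $K_X$ is trivial, and either $c_2(X)\equiv0$ or $X$ is Calabi--Yau.
\end{enumerate}
\end{lemma}

\begin{proof}
No nonzero class in $H^2(X,\C)$ has square zero. This excludes holomorphic $2$-forms, the classes $\alpha\wedge\bar\alpha$ of holomorphic $1$-forms, and pullbacks of classes of square zero from curves or surfaces. If $K_X\equiv0$, then $\chi(\OO_X)=0$, so $p_g=1$ and $K_X$ is trivial. By the Beauville--Bogomolov theorem, it remains to exclude an \'etale Galois cover by the product of a K3 surface and an elliptic curve. The class of the K3 fibre would descend to a class of square zero.
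\end{proof}

In this situation $2p_g\leq b_3$, and Riemann--Roch gives
\begin{equation}\label{eq:RR}
c_2\cdot K_X=24(p_g-1),\qquad p_1\cdot K_X=K_X^3-48(p_g-1).
\end{equation}
If $K_X$ is nef and big, the Miyaoka--Yau inequality says
\begin{equation}\label{eq:MY}
0<K_X^3\leq 64(p_g-1).
\end{equation}

\subsection{Minimal models}
All $\Q$-factorial terminal minimal models of a smooth minimal threefold are smooth, and they are connected by flops \cite{Ko}. We identify divisors on these models by strict transform. This preserves integral classes, pseudoeffective cones and volumes.

\begin{lemma}\label{lem:index}
Let $\pi:X\to Y$ be a crepant birational morphism of projective threefolds, with $X$ smooth and $Y$ normal and $\Q$-factorial. If $\pi$ has $k$ exceptional divisors, then there is a positive integer $n\leq3^k$ such that $n\pi^*G$ is integral for every Weil divisor $G$ on $Y$.
\end{lemma}

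\begin{proof}
Let $E_1,\dots,E_k$ be the exceptional divisors, and let $\tilde E_j$ be the minimal resolution of the normalization of $E_j$. It is covered by curves $C_j$, contracted by $\pi$, with $K_{\tilde E_j}\cdot C_j\geq-3$. Indeed, if $\pi(E_j)$ is a curve, we take components of general fibres. Otherwise we use that $\tilde E_j$ is $\PP^2$, is ruled, or has pseudoeffective canonical class. By adjunction, $E_j|_{\tilde E_j}-K_{\tilde E_j}$ is effective up to a class pulled back from $Y$. So for general $C_j$ we have $E_j\cdot C_j\geq-3$, and $E_i\cdot C_j\geq0$ for $i\neq j$.

Let $A=(-E_i\cdot C_j)_{j,i}$. As $Y$ is $\Q$-factorial, some $-\sum e_iE_i$ with all $e_i>0$ is $\pi$-ample. So $A$ has nonpositive off-diagonal entries and maps a positive vector to a positive vector. These properties force a positive diagonal. Gaussian elimination preserves them and does not increase diagonal entries. Hence $0<\det A\leq3^k$. The coefficients of the $E_i$ in $\pi^*G$ solve a system $Aa=z$ with $z$ integral, so $n=\det A$ works.
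\end{proof}

\section{Divisors on Calabi--Yau threefolds}

In this section $X$ is a Calabi--Yau threefold and $\omega$ is a real ample class. Recall that $c_2(X)$ is nonnegative on nef classes \cite{Mi}. For every subsheaf $\mathcal G$ of $T_X$ or $\Omega_X$, the class $-c_1(\mathcal G)$ is pseudoeffective \cite{CP}. It is nonzero if $\mathcal G$ has rank $1$ or $2$, because $X$ has holonomy $\mathrm{SU}(3)$ and so $T_X$ is stable.

\subsection{Prime divisors}
The next lemma is essentially due to Wilson.

\begin{lemma}\label{lem:wilson}
For every minimal model $X'$ of $X$ we have $c_2(X')\cdot\omega\geq c_2(X)\cdot\omega$. Every prime divisor $E$ on $X$ satisfies
\[
c_2(X)\cdot E\geq-8,\qquad E^3\leq\max\{10,\ (E\cdot\omega^2)^3/(\omega^3)^2\}.
\]
\end{lemma}

\begin{proof}
We use two facts from \cite[Sections 1 and 2]{Wi}. They concern a neighbourhood of the exceptional locus, so $\pi_1(X)$ plays no role. First, the flop of a $D$-negative extremal ray increases $D^3$ and decreases $c_2\cdot D$. Second, the exceptional divisor $E$ of an extremal contraction is either a generalized del Pezzo surface with $\chi(\OO_E)=1$ and $E^3\leq9$, or a conic bundle over a smooth curve.

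The first claim follows, because $X$ is obtained from $X'$ by $\omega$-negative flops. After $E$-negative flops, $E$ becomes nef or exceptional. In the nef case, we get $c_2(X)\cdot E\geq0$ and $E^3\leq\vol(E)\leq(E\cdot\omega^2)^3/(\omega^3)^2$ by the Khovanskii--Teissier inequality. So it suffices to show $E^3\leq10$ and $c_2\cdot E\geq-8$ for exceptional $E$. Riemann--Roch gives $c_2\cdot E=12\chi(\OO_E)-2E^3$, which settles the del Pezzo case.

Let $E$ be a conic bundle over a curve of genus $g$, and let $V$ be the direct image of $\OO_E(-E)=\omega_E^{-1}$. Then $\deg V=E^3+2g-2$, and $E\subset\PP(V)$ is defined by a section of $S^2V\otimes L$, where $\deg L=2-2g-\deg V$. If the general fibre is smooth, the discriminant gives $2\deg V+3\deg L\geq0$, that is, $E^3\leq8(1-g)$. Otherwise the section lies in $S^2V'\otimes L$ for a rank two subbundle $V'$, and its discriminant gives $\deg V'+\deg L\geq0$. The curve of vertices has conormal bundle $V'\otimes(V/V')^{-1}$ in $X$, which therefore has degree $2-2g$. Together these give $E^3\leq10(1-g)$. As $\chi(\OO_E)=1-g$, both bounds follow.
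\end{proof}

\begin{lemma}\label{lem:negativity}
Every prime divisor $E$ on $X$ satisfies $E^2\cdot\omega\geq-\frac32\,c_2(X)\cdot\omega$.
\end{lemma}

\begin{proof}
We may assume that $\omega$ is rational. Let $\mathcal T$ be the kernel of $T_X\to\OO_E(E)$. The cokernel has dimension at most one, so $c_1(\mathcal T)=-E$ and $\mathrm{ch}_2(\mathcal T)=-c_2(X)-E^2/2+R$ with an effective $1$-cycle $R$. Hence
\[
(6c_2(\mathcal T)-2c_1(\mathcal T)^2)\cdot\omega\leq(6c_2(X)+4E^2)\cdot\omega .
\]
Suppose that the right side is negative. Bogomolov's instability theorem, in the higher dimensional form of \cite[Section 2]{Mw}, gives a subsheaf $\mathcal G\subset\mathcal T$ such that $\zeta=c_1(\mathcal G)/\operatorname{rk}\mathcal G+E/3$ satisfies $\zeta^2\cdot\omega>0$ and $\zeta\cdot\omega^2>0$.

As $E^2\cdot\omega<0$, there is $a>0$ such that $\theta=\omega+aE$ satisfies $E\cdot\theta\cdot\omega=0$. The curve class $\theta\cdot\omega$ is nonnegative on all prime divisors, and $\theta^2\cdot\omega=\theta\cdot\omega^2>0$. The Hodge index theorem gives $\zeta\cdot\theta\cdot\omega>0$, that is, $c_1(\mathcal G)\cdot\theta\cdot\omega>0$. But $-c_1(\mathcal G)$ is pseudoeffective.
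\end{proof}

\subsection{An upper bound for the second Chern class}

\begin{proposition}\label{prop:c2}
For all $C,\varepsilon>0$ there is a constant $v_0$, independent of $X$, with the following property. Let $\ell$ be a linear form on $H^2(X,\R)$ which is at least $1$ on every nonzero integral pseudoeffective class. If $M$ is a nef integral divisor with $\ell(M)\leq C$ and $M^3\geq v_0$, then $c_2(X)\cdot M\leq\varepsilon M^3$.
\end{proposition}

\begin{proof}
Kawamata--Viehweg vanishing gives
\[
h:=h^0(X,M)=\tfrac16M^3+\tfrac1{12}c_2(X)\cdot M\geq\tfrac16M^3 .
\]
Fix a positive integer $t$ with $2(1+3/t)^3-2\leq\varepsilon$.

Suppose first that $M$ has Seshadri constant at least $t$ at some point $x$. Then $kM$ separates $(kt-4)$-jets at $x$, by the same vanishing theorem. Attach to a section the exponent of its lowest monomial at $x$ in the graded lexicographic order. The associated Okounkov body $B\subset\R^3$ has volume $M^3/6$ \cite{LM}. It contains $h$ lattice points and the simplex spanned by $0,te_1,te_2,te_3$. So $B+[0,1]^3\subset(1+3/t)B$, and $h\leq(1+3/t)^3M^3/6$. This gives the assertion.

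Now suppose that all Seshadri constants of $M$ are smaller than $t$. We show that $h$, and hence $M^3$, is bounded in terms of $C$ and $t$. Filter $H^0(M)\otimes\OO_X$ by the kernels of the jet evaluation maps. The graded pieces are subsheaves $\mathcal W_j\subset S^j\Omega_X\otimes M$, of ranks $w_j$ with $\sum w_j=h$. The product of their determinants is trivial. We obtain a nonzero section
\[
u\in H^0\Big(X,\ M^{\otimes h}\otimes\bigotimes_j\Lambda^{w_j}S^j\Omega_X\Big).
\]

At a general point $x$, the fibre $W_j$ of $\mathcal W_j$ consists of the degree $j$ terms of the sections vanishing to order at least $j$. Differentiating such sections with respect to $x$ shows that partial derivatives of elements of $W_{j+1}$ lie in $W_j$. Choose a curve $\Gamma$ through $x$ with $M\cdot\Gamma<t\operatorname{mult}_x\Gamma$, and coordinates $z_1,z_2,z_3$ such that the $z_3$-axis lies in its tangent cone. Sections of multiplicity at least $t$ at $x$ vanish on $\Gamma$. So $W_j$ vanishes on the $z_3$-axis for $j\geq t$. By differentiation, every element of every $W_j$ has degree less than $t$ in $z_3$. For the weights $(1,1,-2)$ on $z_1,z_2,z_3$, all weights of $u(x)$ are therefore at least
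\[
m=\sum_jw_j(j-3t).
\]
The existence of a flag with this property is a closed condition on $x$. So it holds at the geometric generic point.

Assume $m>0$. Then $u$ is unstable for $\mathrm{SL}_3$ over $\C(X)$. By Kempf \cite{Ke}, there is an optimal destabilizing one-parameter subgroup $\lambda=(\lambda_1\geq\lambda_2\geq\lambda_3)$ whose flag is defined over $\C(X)$. The smallest $\lambda$-weight $m_0$ of $u$ satisfies $m_0/\|\lambda\|\geq m/\sqrt6$. The flag extends to saturated subsheaves $\mathcal G_k\subset\Omega_X$ of rank $k$, one for each $k$ with $\lambda_k>\lambda_{k+1}$. By Ramanan and Ramanathan \cite[Proposition 1.12]{RR}, some homogeneous polynomial of degree $s>0$ on the weight $m_0$ space is semi-invariant for the Levi subgroup, with character $sm_0\lambda/\|\lambda\|^2$, and does not vanish on the weight $m_0$ part of $u$. Evaluating it on $u$ outside a subset of codimension two shows that
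\[
hM+\frac{m_0}{\|\lambda\|^2}\sum_k(\lambda_k-\lambda_{k+1})\,c_1(\mathcal G_k)
\]
is $\Q$-effective. We have $\ell(c_1(\mathcal G_k))\leq-1$ and $\lambda_1-\lambda_3\geq\|\lambda\|$. Applying $\ell$ gives $m\leq\sqrt6\,Ch$, which is also true if $m\leq0$.

Thus $\sum jw_j\leq(3t+\sqrt6\,C)\sum w_j$. Since $w_j\leq\binom{j+2}2$, this bounds $h$.
\end{proof}

\section{Proof of Theorem \ref{thm:CY}}

We call a pair $(F,c)\in\Lambda_r\otimes\R$ \emph{general} if the following hold.
\begin{enumerate}
\item[(G1)] $F$ is nonsingular, $c$ vanishes on no nonzero rational vector, and the hyperplane $c=0$ is not tangent to the cubic $F=0$. (For $r=2$, the last condition says that they are disjoint.)
\item[(G2)] If $x\neq0$, $c(x)=0$ and $s=\dim\ker F_x$, then $\binom{s+1}2\leq r-2$.
\item[(G3)] If $x\neq0$ and $k=\dim(\ker F_x\cap\ker c)$, then $k+\binom{k+1}2\leq r-1$.
\item[(G4)] If $r=3$, no point of the line $c=0$ lies both on the Hessian curve and on an inflectional tangent of the cubic.
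\end{enumerate}
These conditions hold outside a set of measure zero. For (G2) and (G3), note that a given point $[x]\in\PP^{r-1}$ imposes $1+\binom{s+1}2$ and $k+\binom{k+1}2$ conditions on $(F,c)$, respectively. For (G4), note that a general cubic has smooth Hessian, so $c$ has to avoid only finitely many points.

\begin{theorem}\label{thm:limit}
Let $X_i$ be compact K\"ahler threefolds with $b_2=r$, vanishing real first Chern class and chosen bases of $H^2$. If $T_i\to\infty$ and $T_i^{-1}(F_{X_i},c_2(X_i))$ converges to $(F,c)$, then $(F,c)$ is not general.
\end{theorem}

This implies Theorem \ref{thm:CY}. Indeed, $p_1=-2c_2$, and the limits in the unit box form a compact set of measure zero. It has neighbourhoods of arbitrarily small Jordan content. For large $T$, such a neighbourhood contains all points $T^{-1}(F_X,c_2(X))$ of the box.

Assume for a contradiction that $(F,c)$ is general. By Lemma \ref{lem:nonsing}, we may assume that all $X_i$ are Calabi--Yau. We identify $H^2(X_i,\R)$ with $\R^r$, with its Euclidean norm. Choose ample classes $\omega_i$ of norm one, and pass to a subsequence with $\omega_i\to\xi$. Put $q=F_\xi$. This form has at most one positive eigenvalue, $F(\xi)\geq0$, and $q(\xi,\cdot)\neq0$.

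\subsection{The pseudoeffective cones stay strictly convex}

\begin{lemma}\label{lem:sharp}
There is a linear form $\ell$ on $\R^r$ such that, for all large $i$, every pseudoeffective class $D$ on $X_i$ satisfies $|D|\leq\ell(D)$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the compact set of limits of subsequences of $E_i/|E_i|$, where $E_i$ is any prime divisor on $X_i$. It suffices to show that $0$ is not in the convex hull of $\mathcal P$, for then we may take any $\ell$ with $\ell\geq2$ on $\mathcal P$. Every $e\in\mathcal P$ has the following properties.
\begin{enumerate}
\item[(a)] $c(e)\geq0$ and $q(\xi,e)\geq0$.
\item[(b)] $F_e$ has at most one positive eigenvalue.
\item[(c)] If $c(e)=0$, then $q(e,e)\geq0$.
\item[(d)] If $F(\xi)>0$ and $q(\xi,e)=0$, then $F(e)\leq0$.
\end{enumerate}
Here (a) and (d) follow from Lemma \ref{lem:wilson} and the ampleness of $\omega_i$, and (b) is the Hodge index theorem on $E_i$. In (c), the ray of $e$ is irrational by (G1), so $|E_i|\to\infty$. We then divide the inequality of Lemma \ref{lem:negativity} by $T_i|E_i|^2$.

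Suppose that $\sum t_je_j=0$ with $t_j>0$, $e_j\in\mathcal P$ and a minimal number of terms. Then every proper subset of the $e_j$ is linearly independent. By (a), each $e_j$ lies in $\ker c$ and in the hyperplane $\xi^\perp=\ker q(\xi,\cdot)$. On $\xi^\perp$, the form $q$ is negative semidefinite. Its radical there is $\ker q$ if $F(\xi)>0$, and $\ker q\oplus\R\xi$ if $F(\xi)=0$. By (c), all $e_j$ lie in this radical.

Let $k=\dim(\ker q\cap\ker c)$. We claim that some $e_j$ has rank at most $\max\{2,k+1\}$. By (b), each $F_{e_j}$ is negative semidefinite on a hyperplane $H_j$. If $e_j\notin\ker q$, we can take $H_j=\xi^\perp$, because $\xi$ is then isotropic for $F_{e_j}$ with orthogonal complement $\xi^\perp$. The relation shows that $F_{e_j}$ is positive semidefinite on $\bigcap_{l\neq j}H_l$. So the rank of $e_j$ exceeds the codimension of this intersection by at most one. Let $J=\{j\mid e_j\in\ker q\}$. If $J$ is empty, the codimension is $1$. If $J$ contains all indices, then $|J|\leq k+1$, and otherwise $|J|\leq k$. In both cases the codimension is at most $k$ for $j\in J$. This proves the claim.

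Suppose $k\geq2$, and put $s=r-k-1$. Then (G3) gives $s\geq\binom{k+1}2\geq k+1$. The claim and (G2) give $\binom{s+1}2\leq s+k-1$, that is, $\binom s2\leq k-1$. This is impossible. So $k\leq1$, and some $e=e_j$ has rank at most $2$. Now (G2) forces $r\in\{2,3\}$.

If $F(\xi)>0$, all $e_j$ lie on one line. So $\pm e\in\mathcal P$, and $F(e)=0$ by (d). This contradicts (G1) if $r=2$. If $r=3$, then $e$ is a flex, contrary to (G4).

Let $F(\xi)=0$. If $r=2$, then $e=\pm\xi$, contrary to (G1). If $r=3$, then $q$ is degenerate, since otherwise $e=\pm\xi$ would have rank $3$. So $\xi$ is a flex, and $e$ lies on the Hessian and on the tangent $\xi^\perp$. This again contradicts (G4).
\end{proof}

\subsection{The volume function}

\begin{lemma}\label{lem:volume}
There is a constant $C$ such that on $X_i$, for all large $i$,
\begin{enumerate}
\item $\vol(D)\leq CT_i\,\ell(D)^3$ for every big class $D$;
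\item $\vol(\omega_i+v)\geq\omega_i^3+3\omega_i^2\cdot v-CT_i|v|^2$ whenever $|v|\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a compact segment $D_t=D+tv$ in the big cone. The function $g(t)=\vol(D_t)$ is $C^1$ \cite{BFJ}. By \cite[Corollary 1.1.5]{BCHM}, the segment is a finite union of intervals, on each of which the $D_t$ have a common $\Q$-factorial minimal model $\phi:X_i\dashrightarrow Y$. There $g(t)=(\phi_*D_t)^3$.

Let $\alpha:W\to X_i$ and $\beta:W\to Y$ resolve $\phi$, and put $P_t=\alpha_*\beta^*\phi_*D_t$. Both $P_t$ and $D_t-P_t$ are pseudoeffective, so $|P_t|\leq\ell(D_t)$. Write $\alpha^*v=\beta^*\phi_*v+G$, where $G$ is $\beta$-exceptional. As $\phi_*D_t$ is nef, $\beta^*\phi_*D_t\cdot G^2\leq0$. Hence
\[
g''(t)=6\,\phi_*D_t\cdot(\phi_*v)^2\geq6\,P_t\cdot v^2\geq-C'T_i\,\ell(D_t)\,|v|^2 ,
\]
with $C'$ independent of $i$.

Statement (1) is clear if $r=1$. Otherwise take a unit vector $v\in\ker\ell$. The line $D+\R v$ meets the big cone in an interval of length at most $2\ell(D)$, and $g$ vanishes at both ends. So the bound on $g''$ gives (1).

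For (2), the bound gives $\vol(\omega_i+tv)\geq\omega_i^3+3t\omega_i^2\cdot v-CT_it^2|v|^2$ for $t\in[0,1]$, as long as the segment remains big. We may assume that the right side is positive at $t=1$. By concavity it is then positive on $[0,1]$, so the segment does remain big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Consider the nonempty open set
\[
\mathcal U=\{\xi+v \mid |v|<1,\ F(\xi)+3q(\xi,v)>C|v|^2\}.
\]
If $y_i\to y\in\mathcal U$, then $\liminf\vol_{X_i}(y_i)/T_i>0$ by Lemma \ref{lem:volume}. By Lemmas \ref{lem:wilson} and \ref{lem:sharp},
\begin{equation}\label{eq:c2psef}
c_2(X')\cdot G\geq-8\,\ell(G)
\end{equation}
for every minimal model $X'$ of $X_i$ and every pseudoeffective class $G$. In particular, $c\geq0$ on $\mathcal U$.

We claim that $c(\xi)=0$. Let $D$ be an integral vector which is a positive multiple of a point of $\mathcal U$. There is $\delta>0$ such that $D-\delta\omega_i$ is big on $X_i$ for all large $i$, and $\vol_{X_i}(D)/T_i$ stays between two positive constants. Let $X_i\dashrightarrow Y_i$ be a minimal model for $D$, and let $\pi:X_i'\to Y_i$ be a $\Q$-factorial terminalization. Then $X_i'$ is a minimal model of $X_i$, hence Calabi--Yau.

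The class $P_i=\pi^*\pi_*D$ is nef on $X_i'$, with $P_i^3=\vol(D)$ and $\ell(P_i)\leq\ell(D)$. By Lemma \ref{lem:index}, $n_iP_i$ is integral for some positive integer $n_i\leq3^r$. Proposition \ref{prop:c2} gives $c_2(X_i')\cdot P_i=o(T_i)$. Since $\omega_i$ is movable, $\pi^*\pi_*\omega_i-\omega_i$ is effective. So $P_i-\delta\omega_i$ is pseudoeffective. By Lemma \ref{lem:wilson} and (\ref{eq:c2psef}),
\[
0\leq\delta\,c_2(X_i)\cdot\omega_i\leq\delta\,c_2(X_i')\cdot\omega_i\leq c_2(X_i')\cdot P_i+8\ell(D)=o(T_i).
\]
This proves the claim.

If $F(\xi)>0$, then $\xi\in\mathcal U$, and so $c=0$. If $F(\xi)=0$, then $c(v)\geq0$ whenever $q(\xi,v)>0$, so $c$ is a multiple of $q(\xi,\cdot)$. Both conclusions contradict (G1).
\end{proof}

\section{Elliptic threefolds}

Let $X$ be a smooth projective threefold with $K_X$ nef, Kodaira dimension two, $F_X$ nonsingular, $b_2=r$ and $b_3\leq b$. In this section, all bounds and finite lists depend only on $r$ and $b$.

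By abundance, there is an elliptic fibration $f:X\to S$ with $K_X\sim_\Q f^*A$ and $A$ ample. By Lemma \ref{lem:nonsing}, $\rho(S)=1$. For a curve $\Gamma\subset S$, let $e_\Gamma$ and $m_\Gamma$ be the Euler number and the multiplicity of the fibre over its general point. Put $\Delta=\sum e_\Gamma\Gamma$. The canonical bundle formula \cite{Na} gives a klt pair $(S,\Theta)$ with
\[
A\sim_\Q K_S+\Theta,\qquad\Theta\equiv\tfrac1{12}\Delta+\sum_\Gamma(1-1/m_\Gamma)\Gamma ,
\]
whose coefficients lie in the DCC set $\{\frac1{12},\frac16,\frac14,\frac13\}\cup\{1-\frac1m\mid m\geq1\}$. For a general very ample curve $C\subset S$, adjunction gives $c_2(X)\cdot f^*C=e(f^{-1}C)=\Delta\cdot C$. So by (\ref{eq:RR}),
\begin{equation}\label{eq:disc}
\Delta\cdot A=c_2(X)\cdot K_X=-24\chi(\OO_X)\leq12b .
\end{equation}

Let $E_1,\dots,E_k$ be the prime divisors which $f$ maps to points. For an ample class $w$, the form $G\mapsto G^2\cdot w$ is negative definite on the divisors $\sum a_jE_j$, as one sees on a general hyperplane section. In particular $k<r$. The \emph{degree} of a class is its degree on a general fibre of $f$.

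\subsection{Fibrations with nonzero discriminant}

\begin{proposition}\label{prop:elliptic}
If $\chi(\OO_X)\neq0$, then $A^2$ lies in a finite set and $f$ has a rational multisection of bounded degree.
\end{proposition}

\begin{proof}
\emph{Step 1: the base.} Run the minimal model program for $(X,\varepsilon\sum E_j)$ over $S$, with small $\varepsilon>0$. By negativity on a general hyperplane section, it contracts exactly the $E_j$. On the resulting model $Y$, the pullback of $\Gamma/m_\Gamma$ is an integral Weil divisor. A $\Q$-factorial terminalization of $Y$ is a minimal model of $X$. So Lemma \ref{lem:index} gives $n\leq3^r$ such that $nf^*\Gamma/m_\Gamma$ is integral on $X$ for all $\Gamma$. Write $\Gamma\equiv\gamma_\Gamma A$. Intersecting with $c_2(X)$ gives
\begin{equation}\label{eq:gamma}
n\,(c_2(X)\cdot K_X)\,\gamma_\Gamma/m_\Gamma\in\Z_{>0}.
\end{equation}

By \cite[Lemma 7.3]{HMX}, there is a universal constant $\beta<1$ such that $K_S+\beta\Theta$ is pseudoeffective. So $\Theta$ is numerically a bounded multiple of $A$. Together with (\ref{eq:disc}) and (\ref{eq:gamma}), this bounds the number of curves with $e_\Gamma>0$ or $m_\Gamma>1$, and leaves finitely many possibilities for their triples $(e_\Gamma,m_\Gamma,\gamma_\Gamma)$. Hence $\Delta\equiv\delta A$ with $\delta>0$ in a finite set. By (\ref{eq:disc}), $A^2$ lies in a finite set. By Alexeev's theorem \cite{Al}, the pairs $(S,\operatorname{Supp}\Theta)$ are then bounded.

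\emph{Step 2: the monodromy.} Choose a reduced curve $Z\subset S$ of bounded degree which contains $\operatorname{Sing}S$ and all $\Gamma$ with $e_\Gamma>0$ or $m_\Gamma>1$. If the $j$-invariant is not constant, we also include the curves $j=0$ and $j=1728$. This is possible because the polar divisor of $j$ is at most $\Delta$. The surface $U=S\setminus Z$ is smooth and affine. The map $f$ is smooth over the complement $U^\circ$ of a finite subset of $U$. Put $X^\circ=f^{-1}(U^\circ)$. The local system $R^1f_*\Z$ on $U^\circ$ extends to a local system $\V$ on $U$, and $H^l(U^\circ,\V)=H^l(U,\V)$ for $l\leq2$.

The triples $(S,Z,\V)$ have finitely many topological types. Indeed, the triples $(S,Z,j)$ are bounded. If $j$ is not constant, the homotopy class of $j:U\to\C\setminus\{0,1728\}$ determines the monodromy in $\mathrm{PSL}_2(\Z)$, which has finitely many lifts to $\mathrm{SL}_2(\Z)$. If $j$ is constant, the monodromy lies in a finite subgroup of $\mathrm{SL}_2(\Z)$.

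The Leray spectral sequence of $X^\circ\to U^\circ$ degenerates over $\Q$. The group $H^3(U^\circ,\Z)$ is torsion free, because $H^3(U,\Z)=0$. So every class in $H^1(U,\V)$ lifts to a class of degree zero in $H^2(X^\circ,\Z)$. Moreover, some $w\in H^2(X^\circ,\Z)$ has positive degree dividing the order of $H^2(U,\V)_{\mathrm{tors}}$. This degree is bounded. We now modify $w$ so that it extends to $X$.

\emph{Step 3: residues.} For each component $\Gamma$ of $Z$, take a small disc $\mathbb D$ transversal to $\Gamma$ at a general point, with boundary $\partial_\Gamma$. By Zariski's lemma, the image of $H^2(f^{-1}\mathbb D,\Q)$ in $H^2(f^{-1}\partial_\Gamma,\Q)$ is spanned by one class $\eta_\Gamma$ of degree one. The class $m_\Gamma\eta_\Gamma$ is integral, since $m_\Gamma$ is the divisibility of the fibre class in $H_2(f^{-1}\mathbb D,\Z)$. For $\alpha\in H^2(X^\circ,\Q)$, put
\[
\res(\alpha)=\big(\alpha|_{f^{-1}\partial_\Gamma}-\deg(\alpha)\,\eta_\Gamma\big)_\Gamma\ \in\ \bigoplus_\Gamma H^1(\partial_\Gamma,\V)\otimes\Q .
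\]
This vanishes on classes from $X$. Subtracting from $w$ such a class of the same degree, we see that $\res(w)$ lies in the rational span of the image of
\[
H^1(U,\V)\longrightarrow\bigoplus_\Gamma H^1(\partial_\Gamma,\V).
\]
These homomorphisms come from a finite list, and $\res(w)$ has bounded denominators. So a bounded multiple of $\res(w)$ is the residue of an integral class of degree zero. We obtain $\alpha\in H^2(X^\circ,\Z)$ of bounded degree $d>0$ with $\res(\alpha)=0$.

\emph{Step 4: extension.} Let $C\subset S$ be a general very ample curve, $R=f^{-1}(C)$ and $R^\circ=R\cap X^\circ$. By Mayer--Vietoris, $\alpha|_{R^\circ}$ extends rationally to $R$, so it has weight two. As $\pi_1(C\cap U)\to\pi_1(U)$ is onto, the kernel of $H^2(X^\circ,\Q)\to H^2(R^\circ,\Q)$ is $f^*H^2(U^\circ,\Q)$. Strictness of morphisms of mixed Hodge structures now gives
\[
\alpha=D|_{X^\circ}+f^*\gamma,\qquad D\in H^2(X,\Q),\quad\gamma\in H^2(U^\circ,\Q).
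\]
The integral class $\alpha'=2d\alpha-f^*f_*(\alpha^2)$ has degree $2d^2$. Rationally, it is the restriction of the $\Q$-divisor class $2dD-f^*f_*(D^2)$.

Finally, $H^3(X,X^\circ;\Z)=H_3(X\setminus X^\circ,\Z)$ embeds into the first integral cohomology of a smooth open surface in $X\setminus X^\circ$. So it is torsion free, and $\alpha'$ extends to an integral class on $X$. This is a divisor class by Lemma \ref{lem:nonsing}. It is effective on the generic fibre, so $f$ has a rational multisection of degree at most $2d^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
By abundance, Kodaira dimension zero is excluded by $\chi(\OO_X)\neq0$, and Kodaira dimension one by Lemma \ref{lem:nonsing}. Minimal threefolds of Kodaira dimension two with fixed $A^2$ and a rational multisection of fixed degree are bounded \cite[Theorem 1.3]{FHS}, so Proposition \ref{prop:elliptic} settles this case. Minimal threefolds of general type with bounded volume are bounded \cite{MST}, and (\ref{eq:MY}) bounds the volume.
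\end{proof}

\subsection{Fibrations with vanishing discriminant}

\begin{proposition}\label{prop:isotrivial}
If $\chi(\OO_X)=0$, then $K_X$ has rank at most $2$, and $K_X^3=p_1\cdot K_X=0$.
\end{proposition}

\begin{proof}
The equalities follow from (\ref{eq:RR}). By (\ref{eq:disc}), $\Delta=0$. So outside a finite subset of $S$, all reduced fibres are smooth elliptic curves and the $R^lf_*\Q$ are local systems. The classes of vertical divisors are spanned by $K_X$ and the $E_j$. Since $K_X\cdot E_j\equiv0$, it suffices to show that every divisor $v$ of degree zero lies numerically in this span.

Let $s\in S$. As $(S,s)$ is a quotient singularity, a punctured neighbourhood $B^*$ of $s$ has vanishing $H^1$ and $H^2$ with coefficients in any rational local system. By the Leray spectral sequence, $v$ vanishes in $H^2(f^{-1}B^*,\Q)$. So near $f^{-1}(s)$ it is a rational combination of the $E_j$ over $s$. After subtracting these and taking a multiple, we may assume that $v$ is integral and numerically trivial over $S$.

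Let $\tau$ be the translation by $v$ on the generic fibre. As $X$ is minimal, $\tau$ is an automorphism of $X$ in codimension one. By the negativity lemma, it preserves numerical equivalence over $S$. After taking a further multiple of $v$, it fixes each $E_j$. Let $w$ be an ample divisor of degree $d$. Up to replacing $\tau$ by its inverse,
\begin{equation}\label{eq:translation}
(\tau^n)^*w\equiv w+ndv\quad\text{modulo vertical divisors.}
\end{equation}
So over $S$ we have $\tau^*w\equiv w+G$ with $G=\sum a_jE_j$, and $(\tau^n)^*w\equiv w+nG$ for all $n\in\Z$. These classes are movable, hence nonnegative on the curves $E_j\cdot w$. Therefore $G^2\cdot w=0$, and $G=0$. So $\tau^*w$ is $f$-ample and $\tau$ is biregular. A nonsingular cubic form has finitely many linear automorphisms, so $\tau^*$ has finite order. Now (\ref{eq:translation}) shows that $v$ is numerically vertical.
\end{proof}

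\section{Non-minimal threefolds}

\begin{proposition}\label{prop:nonminimal}
Consider the smooth projective threefolds $X$ with $b_2=r$, $b_3\leq b$, $F_X$ nonsingular and $K_X$ not nef. Their pairs $(F_X,p_1(X))$ form a thin set. If $r\geq3$, each of them has a nonzero rational class of rank at most $2$.
\end{proposition}

\begin{proof}
For $r=1$ this follows from the boundedness of Fano threefolds. Let $r\geq2$. By Mori's classification \cite{Mo} and Lemma \ref{lem:nonsing}, an extremal contraction $\pi:X\to Y$ is of one of the following types.
\begin{enumerate}
\item[(A)] A conic bundle over a smooth surface with $b_2=1$. Then $r=2$.
\item[(B)] The contraction of a divisor $E$ to a point. Then $E$ has rank $1$, and $K_X=\pi^*K_Y+aE$ with $(a,E^3)\in\{(2,1),(1,2),(\frac12,4)\}$.
\item[(C)] The blow-up of a smooth curve $C$ of genus $g\leq b/2$ in a smooth threefold. The exceptional divisor $E$ has rank at most $b_2(E)=2$.
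\end{enumerate}
In type (C), $F_Y$ is nonsingular and $b_3(Y)\leq b$. For classes $x,y$ from $Y$ we have
\begin{equation}\label{eq:blowup}
\begin{gathered}
E\cdot x\cdot y=0,\qquad E^2\cdot x=-C\cdot x,\qquad p_1(X)\cdot x=(p_1(Y)-3C)\cdot x,\\
E^3=p_1(X)\cdot E=K_Y\cdot C+2-2g .
\end{gathered}
\end{equation}
Lemma \ref{lem:rank} settles $r\geq4$, and type (B) for $r=3$.

\emph{The case $r=2$.} Write $(F,p)=(F_X,p_1(X))$. In type (A), $F$ has a rational zero. In type (B), its Hessian has one. In type (C) with $K_Y\equiv0$, the class $E$ is a zero of $F$ if $g=1$, and of $(2-2g)^2F-p^3$ otherwise. For generic $(F,p)$, these binary forms are irreducible of degree at least two, so we get thin sets. In type (C) with $K_Y\not\equiv0$, one of $\pm K_Y$ is ample. So $K_Y^3$ and $p_1\cdot K_Y$ are bounded, by the boundedness of Fano threefolds, (\ref{eq:RR}) and (\ref{eq:MY}). In the basis $K_Y,E$, the pair $(F,p)$ then depends on finitely many choices and the single parameter $K_Y\cdot C$. With changes of basis, this gives a set of dimension at most $5<6=N$.

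We need one more fact for $r=2$: \emph{the triples $(F_X,p_1(X),K_X)\in\mathbb A^8$ lie in a $\GL_2$-invariant subvariety of dimension at most $6$.} This is clear for those with $K_X\equiv0$. For the others, (\ref{eq:RR}) confines $p_1(X)$ to finitely many lines once $(F_X,K_X)$ is given. So it suffices to see that the pairs $(F_X,K_X)$ lie in a set of dimension at most $5$. If $K_X$ is nef, or in type (C) with $K_Y\equiv0$, this holds because $K_X^3$ is bounded. In the other cases, we give a basis in which $(F_X,K_X)$ depends on one parameter and finitely many choices. For type (C) this was done above. In type (B), take $E$ and the real class from $Y$ with cube $1$. In type (A), take $K_X$ and the ample generator $H$ of $Y$. Then
\[
H^3=0,\qquad H^2\cdot K_X=-2,\qquad H\cdot K_X^2=-(4K_Y+\Delta)\cdot H ,
\]
where $K_Y\equiv\pm3H$ and $\Delta$ is the discriminant curve. Its degree is bounded because $e(X)=6-\Delta\cdot(\Delta+K_Y)$. So only $K_X^3$ is free.

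\emph{The case $r=3$, type} (C). Let $Z\subset\mathbb A^{13}\times\PP^2$ be the Zariski closure of the triples $(F_X,p_1(X),[E])$. By (\ref{eq:blowup}), such a triple is determined by $(F_Y,p_1(Y),K_Y)$, the class of $C$, the bounded number $g$ and a change of basis in $\GL_3$. Changes of basis in $H^2(Y)$ act freely on these data and preserve the triple. Hence
\[
\dim Z\leq6+2+9-4=13=N .
\]
A rational section of $Z\to\mathbb A^{13}$ would give a point of the generic Hessian curve over $\Q(\mathbb A^{13})$. By specialization, the Hessian of every plane cubic over $\Q$ would have a rational point. But $x^3+2y^3+4z^3+6xyz$ has Hessian $x^3+2y^3+4z^3-10xyz$, up to a factor. In an integral zero of this form, $x$, $y$ and $z$ are successively seen to be even. So there is no rational section, and we get a thin set.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
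Singular cubic forms are not Zariski dense. So we may assume that $F_X$ is nonsingular, and then $X$ is projective by Lemma \ref{lem:nonsing}. The threefolds with $K_X$ not nef give a thin set by Proposition \ref{prop:nonminimal}.

Let $K_X$ be nef. By Theorem \ref{thm:bounded}, the threefolds with $\chi(\OO_X)\neq0$ give finitely many $\GL_r(\Z)$-orbits. These are not Zariski dense, since $r^2<N$. If $\chi(\OO_X)=0$, the Kodaira dimension is two or zero, by (\ref{eq:MY}), abundance and Lemma \ref{lem:nonsing}. The first case gives a set which is not Zariski dense, by Proposition \ref{prop:isotrivial} and Lemma \ref{lem:rank}(3). The second case gives a set of density zero by Theorem \ref{thm:CY}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:homotopy}]
If $F_X$ is nonsingular and $K_X$ is nontrivial, then $K_X\not\equiv0$ by Lemma \ref{lem:nonsing}. By the same case distinction, $F_X$ has a nonzero rational vector of rank at most $2$ or lies in one of finitely many $\GL_r$-orbits. We conclude by Lemma \ref{lem:rank}(1), since $r^2<\binom{r+2}3$ for $r\geq4$.
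\end{proof}

\end{document}
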